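\documentclass[pra,onecolumn]{revtex4}
\usepackage{amsmath,amssymb,bm}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\br}{{\bf r}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bw}{{\bf w}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Dimensional reduction of a confined Bose gas \\
with an optimal error bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bosons with a repulsive finite-range interaction under transverse
harmonic confinement. Without any ansatz on the many-body state, we prove that
their zero-temperature pressure equals that of an exactly solvable
one-dimensional (1D) gas up to an error $C(1+|a|)\mu^3$. Here $\mu$ is the
chemical potential, assumed small, and $a$ is the 1D scattering length of two
confined atoms, both in oscillator units. The solvable gas is the Lieb-Liniger
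model for $a<0$ and the hard-rod gas for $a\geq 0$. The bound includes hard
spheres, is uniform from the mean-field to the Tonks-Girardeau regime, and is of
optimal order. It establishes Olshanii's shift of the coupling constant in the
many-body energy, a correction which the generalized Lieb-Liniger theory misses.
For strictly 1D bosons the same proof shows that the second-order term of the
low-density energy is universal, which answers a question of Agerskov, Reuvers
and Solovej for finite-range potentials.
\end{abstract}

\maketitle

\section{Introduction}

Bosonic atoms in a tight waveguide are usually described by the Lieb-Liniger
model \cite{LL}. At density $\rho$ and coupling $g$ its energy per unit length is
$\frac12\rho^3f_{\rm LL}(g/\rho)$, where $f_{\rm LL}$ is smooth and increasing,
$f_{\rm LL}(\gamma)\sim\gamma$ for $\gamma\to0$, and
$f_{\rm LL}(\gamma)=\frac{\pi^2}{3}(1+2/\gamma)^{-2}+O(\gamma^{-3})$ for
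$\gamma\to\infty$. A real waveguide has a finite width, and this changes the
equation of state. Salasnich \cite{sala} reduced the three-dimensional (3D) field
theory by assuming that the field operator, acting on the ground state, has a
Gaussian transverse profile of adjustable width $\sigma$. For a uniform gas this
gives the generalized Lieb-Liniger energy of Ref.~\cite{SPR},
\beq
e_{\rm G}(\rho)=\min_\sigma\Big[\frac{\rho^3}{2}
f_{\rm LL}\Big(\frac{2a_s}{\rho\sigma^2}\Big)
+\frac{\rho}{2}\Big(\frac{1}{\sigma^2}+\sigma^2-2\Big)\Big],
\label{gll}
\eeq
where $a_s$ is the 3D scattering length in oscillator units. The error of the
ansatz is not controlled.

The rigorous results on this reduction are of leading order. Lieb, Seiringer and
Yngvason \cite{LSY} proved that the ratio of the 3D energy to the Lieb-Liniger
energy with $g=2a_s$ tends to one when $a_s$ and the energy per particle tend to
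zero. Seiringer and Yin \cite{SY} extended this to excited states, with a relative
error containing the term $(Na_s)^{1/8}$ for $N$ atoms. Neither result resolves
the confinement-induced shift of $g$ that Olshanii \cite{olshanii} found for two
atoms. In the many-body problem this shift is supported by Monte Carlo
calculations \cite{ABGG} and, at weak coupling, by Bogoliubov theory \cite{ilg}.
Perturbation theory also predicts a three-body attraction of order $a_s^2$
\cite{muryshev,mazets}. For strictly 1D bosons, Agerskov, Reuvers and Solovej
\cite{ARS} proved the expansion
$\frac{\pi^2}{6}\rho^3[1+2\rho a+O(\rho^{6/5})]$ for potentials of finite range,
and treated decaying tails as well. Their first open problem is the universality
of the next term, suggested by the solvable cases \cite{ABKLM}.

In this paper we carry out the dimensional reduction with an error of the order of
the three-body attraction. We deform the true interaction into a purely axial one
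while keeping the 1D scattering length fixed, and show that the pressure hardly
changes. The physical reason is the adiabatic relation of Tan \cite{tan} (see
Ref.~\cite{OD} for 1D): if the pair density is proportional at short distance to
the squared scattering solution, the energy responds only to changes of the
scattering length. Most of the work consists in proving this proportionality with
an error independent of the size of the system.

In the first part (Sec.~II) we state the result and study two confined atoms. In
the second part (Secs.~III and IV) we bound the local correlations of the exact
ground state and complete the proof. There we use Schr\"odinger inequalities for
reduced densities, an idea of M. and T. Hoffmann-Ostenhof \cite{HO}; a related
heat-kernel argument for Bose gases is due to Lieb and Seiringer \cite{LS}. In
Sec.~V we derive the equation of state and compare it with Eq.~(\ref{gll}).

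\section{Bosons in a harmonic waveguide}

We set $\hbar$, the atomic mass and the trap frequency equal to one. A position is
$\br=(x,z)$, with $x\in\mathbb R^d$ and $z$ on a ring of length $L$. The waveguide
has $d=2$, while $d=0$ is the strictly 1D gas. The Hamiltonian is
\beq
H=\sum_{i=1}^N\frac12\big(-\nabla_i^2+|x_i|^2-d\big)
+\sum_{i<j}v(\br_i-\br_j).
\label{ham}
\eeq
The potential $v:\mathbb R^{d+1}\to[0,\infty]$ is measurable, even, not almost
everywhere zero, and vanishes for $|\br|>b$, where $b\geq1$ is fixed. It is
periodized in $z$. With $E(N,L)$ the bosonic ground-state energy, the pressure is
\beq
p_L(\mu)=L^{-1}\max_{N\geq0}\,[\mu N-E(N,L)] .
\eeq
The 1D scattering length $a$ is defined by the behavior $|z|-a$, at large axial
distance, of the even zero-energy solution for two confined atoms. A variational
definition is given in Eq.~(\ref{alpha}). We denote by $p^a_L$ the pressure of 1D
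bosons with interaction $g\delta(z)$, $g=-2/a$, if $a<0$, and that of hard rods of
length $a$ if $a\geq0$.

\medskip\noindent
{\bf Theorem.} {\it There are $\mu_0,C>0$, depending only on $b$, such that for
every $v$ as above, $0<\mu\leq\mu_0$ and $L\geq1/\mu$,}
\beq
|p_L(\mu)-p_L^a(\mu)|\leq C\,(1+|a|)\,\mu^3 .
\label{main}
\eeq

Throughout, $C$ and $c$ are positive constants depending only on $b$. We write
$X\lesssim Y$ for $X\leq CY$, and $X\asymp Y$ if this holds in both directions.
Until Sec.~IV\,C we assume that $v$ is bounded, but no constant depends on
$\sup v$.

\subsection{Transverse motion}

We divide all wave functions by the transverse oscillator ground state. The
one-body operator becomes $h_1=-\frac12\nabla^2+x\cdot\nabla_x$, with measure
$d\nu_1=\pi^{-d/2}e^{-|x|^2}dx\,dz$ and quadratic form
$\frac12\int|\nabla\psi|^2d\nu_1$. For two atoms the center of mass $\bR$, with
operator $h_c\geq0$, separates from the relative position $\br=\br_1-\br_2$. For a
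pair potential $V$ the relative operator, measure and form are
\beq
h=h_0+V,\quad h_0=-\nabla^2+x\cdot\nabla_x,\quad
d\nu=\frac{e^{-|x|^2/2}}{(2\pi)^{d/2}}dx\,dz,\quad
{\cal E}(\varphi)=\int(|\nabla\varphi|^2+V\varphi^2)\,d\nu ,
\eeq
with $z\in\mathbb R$. We write $\la U\ra$ and $\|U\|_\perp$ for the mean and the
$L^2$ norm in the transverse variables. All semigroups are given by the Feynman-Kac
formula. They preserve positivity, and their kernels increase when a nonnegative
potential is dropped.

We use the weights $m_1=e^{|x|^2/8}$ for one atom and $m_k=\prod_{i\leq k}m_1(\br_i)$
for $k\leq4$ atoms. Then $m_2=m(\br)m_c(\bR)$ with $m=e^{|x|^2/16}$. All these
weights have finite norm $\|\cdot\|_\perp$. Mehler's formula for the free
transverse semigroup $P_s$ of one atom gives
\beq
P_sm_1\lesssim m_1\ \ (s\geq0),\qquad
P_s(x,x')\lesssim m_1(x)m_1(x')\ \ (s\geq2),\qquad
|P_sU-\la U\ra|\lesssim e^{-s}\|U\|_\perp m_1\ \ (s\geq1).
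\label{mehler}
\eeq
The first bound is a Gaussian integral. The other two follow from the unit gap and
from $P_s(x,x)\lesssim\exp[2|x|^2/(e^s+1)]\leq m_1^2$ for $s\geq2$. The same bounds
hold for $m_k$, $m$ and $m_c$ with the corresponding semigroups.

\subsection{Deformation at fixed scattering length}

Let $B=b+2$, and let $V\geq0$ be bounded, even and zero for $|z|>b+1$. Let
${\cal H}$ be the space of $\eta\in H^1(\nu)$ with $\la\eta\ra(z)=0$ for $|z|\geq B$.
The transverse gap and the Dirichlet condition on $\la\eta\ra$ give
\beq
\|\nabla\eta\|^2\geq(\pi/2B)^2\|\eta\|^2,\qquad\eta\in{\cal H}.
\label{coer}
\eeq
We define
\beq
2\alpha(V)=\min\{{\cal E}(\varphi):1-\varphi\in{\cal H}\},\qquad
\ell=1/\alpha,\qquad a=B-\ell .
\label{alpha}
\eeq
The minimizer $\varphi$ is unique and even. It is also nonnegative. Indeed,
$|\varphi|$ has the same energy and $\la|\varphi|\ra(\pm B)\geq1$. Making its
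transverse mean constant for $|z|\geq B$ and rescaling would lower the energy,
unless $|\varphi|$ is itself admissible.

The Euler-Lagrange equation says that
\beq
f=\varphi+\alpha y,\qquad y=(|z|-B)_+ ,
\eeq
solves $hf=0$. For $|z|\geq B$ one has $\la f\ra=\alpha(|z|-a)$, so $a$ is the 1D
scattering length. Equation (\ref{alpha}) defines it for unbounded $v$ as well. The
trial function $\min\{1,(|z|-b)_+/2\}$ gives $\alpha(v)\leq1/2$. Hence $a\leq b$,
$\ell\geq2$ and $\ell\asymp1+|a|$.

Let $w$ be the indicator function of $|z|\leq b+1$. The function
$\beta\mapsto\alpha(\beta w)$ is concave and increases from $0$ to $1$. For
$0\leq t\leq1$ there is therefore a unique $\beta_t\geq0$ such that
\beq
V_t=tv+\beta_tw\qquad\mbox{satisfies}\qquad\alpha(V_t)=\alpha(v)=:\alpha .
\eeq
By the implicit function theorem $\beta_t$ is continuously differentiable, and
\beq
\int\dot V_t\,f^2d\nu=0,\qquad\dot\beta_t\leq0,\qquad\beta_1=0,\qquad
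\beta_0\lesssim\alpha .
\label{path}
\eeq
The last bound follows from concavity. The potential $V_0$ depends only on $z$ and
$\alpha$, so at $t=0$ the transverse motion decouples exactly. From now on $V=V_t$,
and all estimates are uniform in $t$.

We need two consequences of Eq.~(\ref{alpha}). Since
$f=e^{-h}f\leq e^{-h_0}f$ and $\|1-\varphi\|\lesssim1$, Eq.~(\ref{mehler}) gives
\beq
\alpha y\leq f\lesssim G,\qquad G(\br):=m(\br)\,(1+|z|/\ell).
\label{fG}
\eeq
The second is an inequality of Dyson's type \cite{dyson},
\beq
\int_{|z|<B}(|\nabla\psi|^2+V\psi^2)\,d\nu\gtrsim\alpha\,\|\psi(\cdot,0)\|_\perp^2 .
\label{dyson}
\eeq
To prove it, let $\bar\psi$ be the mean of $\psi$ over the slab. By Poincar\'e's
inequality the left side controls the squared $H^1$ norm of $\psi-\bar\psi$, and
hence its trace at $z=0$. Cutting $\psi-\bar\psi$ off in $B-1<|z|<B$ and using
Eq.~(\ref{alpha}) shows that it also controls $\alpha\bar\psi^2$.

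\subsection{Short-distance envelope}

To include hard cores we need an envelope which is small where $tv$ is large. Let
\beq
M=m\cosh(\kappa z),\qquad\kappa=1/(2B).
\eeq
For $d=2$ one has $h_0m=(7|x|^2/64-1/4)m$, and for $d=0$ one has $m=1$. In both
cases $h_0M\geq-M$. Let $\eta$ be the minimizer in
\beq
I(t)=\min_{\eta\in H^1(\nu)}\int\big[|\nabla\eta|^2+2\eta^2+tv(M-\eta)^2\big]d\nu ,
\qquad q=q_t:=M-\eta .
\eeq
Truncating $\eta$ shows that $0\leq\eta\leq\max_{|\br|\leq b}M\lesssim1$. The
Euler-Lagrange equation reads $(h_0+2)\eta=tvq$, or equivalently
$(h_0+tv+2)q=(h_0+2)M\geq M$. Thus $q\geq\int_0^\infty e^{-s(h+2)}M\,ds$. The
integrand decreases with $s$, so
\beq
e^{-h}M+\int_0^1e^{-sh}M\,ds\lesssim q\leq M,\qquad(h+2)q\geq0 .
\label{q}
\eeq
In particular $f=e^{-h}f\lesssim q$.

We also have $I(t)=\int tvMq\,d\nu$ and $I'(t)=\int vq^2d\nu$. Let $0\leq\chi\leq1$
be smooth, equal to one for $|\br|\leq b$ and zero for $|\br|\geq b+1$. The trial
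function $M\chi(1-\varphi)$, with $\varphi$ the minimizer (\ref{alpha}) for $v$,
gives $I(1)\lesssim\alpha$. The trial function $1-\chi\eta/M$ in Eq.~(\ref{alpha})
gives $\alpha\lesssim I(t)+\beta_t$. Therefore
\beq
\int tvq_t\,d\nu+\beta_t\asymp\alpha,\qquad
\int_0^1dt\int vq_t^2\,d\nu\lesssim\alpha .
\label{qint}
\eeq

On the ring $V$ is replaced by its periodization $V_L$. We let $h_L=h_0+V_L$ act on
the line. For $0\leq s\leq1$ and $L$ larger than a constant,
\beq
0\leq(e^{-sh}-e^{-sh_L})G\lesssim q/L .
\label{images}
\eeq
Indeed, only paths that reach $|z|\geq L/2$ at some first time $\tau\leq1$
contribute. In that region $q\geq M/2$, so $e^{-s'h_0}G\lesssim G\lesssim q/L$ for
$s'\leq1$. By Eq.~(\ref{q}) and optional stopping, the expectation of
$e^{-2\tau-\int_0^\tau V}q(\br_\tau)1_{\tau\leq1}$ is at most $q(\br)$.

\subsection{Long-time propagation of a pair}

We now show that
\beq
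e^{-sh}G\lesssim G\quad(s\geq0),\qquad
e^{-sh}\big[m(1+z^2/s)\big]\lesssim m\,\frac{\ell+|z|}{\sqrt s}
\quad\mbox{where }\ell+|z|\leq\sqrt s .
\label{surv}
\eeq
If $\phi(z)>0$ and $|\phi''|\leq2\phi$, the formula for $h_0m$ gives
$h(m\phi)\geq m\phi-C\phi$. Consequently
\beq
e^{-sh}(m\phi)\leq e^{-s}m\phi+C\int_0^se^{-(s-\tau)}e^{-\tau h}\phi\,d\tau .
\label{lyap}
\eeq
By Eq.~(\ref{fG}), $e^{-\tau h}y\leq\ell f\lesssim\ell G$. The choice
$\phi=(\ell^2+z^2)^{1/2}$ then proves the first bound.

For the second, $-hy^3=6y$ implies $e^{-\tau h}y^3\leq(y^2+6\tau)\ell f$. By the
Schwarz inequality, $e^{-\tau h}y^2\leq(y^2+6\tau)^{1/2}\ell f$. Moreover
$-h(z^2-B^2)\geq2$, and $e^{-\tau h}1$ decreases with $\tau$. Hence
\beq
2\tau\,e^{-\tau h}1\leq e^{-\tau h}z^2+B^2\leq2e^{-\tau h}y^2+3B^2 .
\eeq
Take $\phi=1+z^2/s$ and a point with $\ell+|z|\leq\sqrt s$. These estimates give
$e^{-\tau h}\phi\lesssim m(\ell+|z|)/\sqrt s$ for $s/2\leq\tau\leq s$, while
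$e^{-\tau h}\phi\leq3$ for $\tau\leq s/2$. Inserting them in Eq.~(\ref{lyap})
proves the second bound.

\subsection{Almost stationary pair functions}

For even $U$ with $|U|/M$ bounded, define the linear functional
$\Lambda U=\la X\ra(B)$, where $X=\int_0^1e^{-sh}U\,ds$. Clearly
$|\Lambda U|\lesssim\sup|U|/M$. We claim that
\beq
|U-e^{-sh}U|\leq\epsilon M\ \mbox{ for all }0\leq s\leq1
\qquad\Longrightarrow\qquad|U-f\,\Lambda U|\lesssim\epsilon M .
\label{liou}
\eeq
Since $|U-X|\leq\epsilon M$, it suffices to bound $Y=X-f\Lambda U$. This function
satisfies $\la Y\ra(\pm B)=0$ and $hY=j$, where $j=U-e^{-h}U$.

Put $\tilde Y=Y-1_{|z|>B}\la Y\ra$ and $\theta=e^{-2\kappa|z-z_0|}$, with $z_0$
arbitrary. We test the equation with $\theta^2\tilde Y\in{\cal H}$. The transverse
mean decouples for $|z|>B$, so
\beq
{\cal E}(\theta\tilde Y)=4\kappa^2\|\theta\tilde Y\|^2+\int\theta^2\tilde Yj\,d\nu .
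\eeq
As $4\kappa^2<(\pi/2B)^2$, Eq.~(\ref{coer}) gives
$\|\theta\tilde Y\|_{H^1}\lesssim\|\theta j\|\lesssim\epsilon e^{\kappa|z_0|}$.
In particular $\la Y\ra$ and $\la Y\ra'$ are $O(\epsilon)$ at some point of
$(B-1,B)$. For $|z|>B-1$ we have $\la Y\ra''=-\la j\ra$, and so
$|\la Y\ra|\lesssim\epsilon e^{\kappa|z|}$. The $L^2$ norm of $Y$ on every slab
$|z-z_0|\leq1$ is thus $O(\epsilon e^{\kappa|z_0|})$. Finally,
$Y=e^{-h}Y+\int_0^1e^{-sh}j\,ds$ and Eq.~(\ref{mehler}) give
$|Y|\lesssim\epsilon M$.

\section{Local correlations of the bosonic field}

In this section the pair potential in Eq.~(\ref{ham}) is $V=V_t$, the chemical
potential is small and $L\geq1/\mu$.

\subsection{Energy of bosons in a cell}

Consider $n\geq2$ bosons in an axial interval of length $\lambda\geq2B$ with
Neumann conditions. We show that their ground-state energy obeys
\beq
E_n\gtrsim n\,\min\{n\alpha/\lambda,\ \lambda^{-2}\}.
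\label{cell}
\eeq
We replace $V$ by the smaller potential
$\tilde v=\min\{1,\ell/(n\lambda)\}\,v_*$, where $v_*=tvq/M+\beta_tw$. We normalize
$\nu_1$ on the cell to a probability measure. Let $P$ project on the constants,
let $Q=1-P$, and let $T$ be the Neumann realization of $h_1$, so that
$T\gtrsim\lambda^{-2}Q$. Let $\bar v$ be the average of $\tilde v(\br_1-\br_2)$ over
both positions. By Eq.~(\ref{qint}),
\beq
\bar v\asymp\min\{\alpha/\lambda,\ 1/(n\lambda^2)\},
\eeq
and the average over one position is everywhere $O(\bar v)$.

We also need the operator bound
\beq
Q\,\tilde v(\cdot-\br')\,Q\lesssim T\qquad\mbox{for every }\br'.
\label{form}
\eeq
The function $\eta$ of Sec.~II\,C is positive for $t>0$ and satisfies
$(h_0+2)\eta\geq c\,tvq\,\eta$. This implies $tvq\lesssim h_0+2$ as forms. After
localization near the ball $|\br|\leq b$ we get $v_*\lesssim1-\nabla^2$ for Lebesgue
measure. That bound is translation invariant, so $v_*(\cdot-\br')\lesssim1+h_1$.

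Now let $\psi=Q\psi$. Let $\psi_J$ be its mean over a subinterval $J$ of length $2B$
that contains the support of $v_*(\cdot-\br')$ in the cell. By extension from $J$
and Poincar\'e's inequality, $\int v_*|\psi-\psi_J|^2\lesssim\int|\nabla\psi|^2$.
Since $\la\psi\ra$ has zero axial average,
$\int v_*|\psi_J|^2\lesssim\alpha\lambda\int|\nabla\psi|^2$. The prefactor in
$\tilde v$ compensates the factor $1+\alpha\lambda$, and Eq.~(\ref{form}) follows.

Let $\psi$ now be the normalized $n$-body ground state, and fix a small constant
$\epsilon$. If $(\psi,T_1\psi)\geq\epsilon n\bar v$, then Eq.~(\ref{cell}) holds.
Otherwise $\|Q_1\psi\|^2\lesssim\epsilon$, and therefore
\beq
(P_1\psi,\tilde v_{12}P_1P_2\psi)=\bar v\,[1+O(\sqrt\epsilon)] .
\eeq
For the remaining term we symmetrize as in Ref.~\cite{pickl}. Put
$\chi_j=T_1^{-1/2}Q_1\tilde v_{1j}P_1P_j\psi$. Equation (\ref{form}) gives
$\|\chi_j\|^2\lesssim\bar v$. For $i\neq j$, $|(\chi_i,\chi_j)|$ is at most the norm
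of ${\sf v}T^{-1}Q{\sf v}$, where ${\sf v}$ is the integral operator with kernel
$\tilde v(\br-\br')$. By Schur's test this norm is
$O(\lambda^2\bar v^2)=O(\bar v/n)$. Hence
\beq
|(Q_1\psi,\tilde v_{12}P_1P_2\psi)|
=\frac{1}{n-1}\Big|\Big(T_1^{1/2}\psi,\sum_{j\geq2}\chi_j\Big)\Big|
\lesssim\sqrt{\epsilon n\bar v}\,\sqrt{\bar v/n}=\sqrt\epsilon\,\bar v .
\eeq
For small $\epsilon$ we obtain
$\bar v/2\leq(\psi,\tilde v_{12}P_1P_2\psi)\leq[\bar v\,(\psi,\tilde v_{12}\psi)]^{1/2}$.
The interaction energy is then at least $n(n-1)\bar v/8$, which proves
Eq.~(\ref{cell}).

Dividing the ring into cells of length comparable to $c/\sqrt\mu$, with $c$ small,
we find that $E(N,L)-2\mu N$ is bounded below in terms of $\alpha$, $\mu$ and $L$.
Only finitely many $N$ therefore matter in the definition of $p_L$.

\subsection{Schr\"odinger inequality and number fluctuations}

Let $N$ maximize $\mu N-E(N,L)$. The normalized ground state $\Psi$ is positive and
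invariant under axial translations. On Fock space,
\beq
K=H-\mu\hat N+Lp_L(\mu)\geq0,\qquad K\Psi=0 .
\eeq
With $\hat\psi$ the field operator, we define for $k\leq4$
\beq
\Phi_k=\hat\psi(\br_1)\cdots\hat\psi(\br_k)\Psi,\qquad u_k=\|\Phi_k\| ,
\eeq
so that $u_k^2$ is the $k$-body density. The Schr\"odinger equation becomes
\beq
(H_k+W_k+K-k\mu)\,\Phi_k=0 .
\label{pull}
\eeq
Here $H_k$ is the Hamiltonian of the $k$ selected atoms, $W_k\geq0$ is their
interaction with the others, and $K$ acts on the others. In the Feynman-Kac formula
we drop $W_k$ and use $\|e^{-sK}\|\leq1$. This gives
\beq
u_k\leq e^{k\mu s}e^{-sH_k}u_k .
\label{sub}
\eeq
We regard $u_k$ as a periodic function on the line. Any pair potential or periodic
image may then be dropped in Eq.~(\ref{sub}).

Let ${\cal N}$ count the atoms in an interval $J$ of length $\mu^{-1/2}$, and let
$\mathbb E$ denote expectation in $\Psi$. Choose $\theta\geq1_J$, supported in the
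tripled interval, with $\theta\lesssim1$ and $|\theta''|\lesssim\mu$. We pair
Eq.~(\ref{pull}) for $k=4$ with $\prod_i\theta(z_i)\Phi_4$ and drop $K$. By symmetry
and translation invariance,
\beq
\int({\cal N}-1)({\cal N}-2)({\cal N}-3)\sum_{i:\,z_i\in J}
\Big[\frac12|\nabla_i\Psi|^2+\sum_{j\neq i}V_L(\br_i-\br_j)\Psi^2\Big]
\leq C\mu\,\mathbb E\,{\cal N}^4 .
\eeq
Divide $J$ into $n_0$ equal cells, and apply Eq.~(\ref{cell}) for each assignment
of the atoms to these cells and to the complement of $J$. The left side is at least
\beq
c\,n_0^2\mu\;\mathbb E\big[({\cal N}-1)({\cal N}-2)({\cal N}-3)
({\cal N}-n_1)_+\big],\qquad n_1=n_0(2+n_0\ell\sqrt\mu).
\eeq
All four factors are at least ${\cal N}/2$ when ${\cal N}\geq6+2n_1$. Taking for $n_0$ a
large constant we conclude that $\mathbb E\,{\cal N}^4\lesssim(1+\ell\sqrt\mu)^4$.

We introduce the density scale and the pair suppression factor
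\beq
n_*=\sqrt\mu+\ell\mu,\qquad\vartheta=\min\{1,\ell\sqrt\mu\},\qquad
\mbox{so that}\quad\vartheta n_*\asymp\ell\mu .
\eeq
By H\"older's inequality, the average of $\|u_k\|_\perp^2$ over any axial cube of
side $\mu^{-1/2}$ is $O(n_*^k)$. Equation (\ref{sub}) with $s=1/\mu$ and no
interactions, together with Eq.~(\ref{mehler}), gives
$u_k\lesssim n_*^{k/2}(1+e^{-1/\mu}m_k)$. A second application gives
\beq
u_k\lesssim n_*^{k/2}\big(e^{-H_k/\mu}1+e^{-1/\mu}m_k\big).
\label{uk}
\eeq

\subsection{Suppression of close pairs and triples}

We write $z_{ij}=z_i-z_j$. Keeping a single pair potential in Eq.~(\ref{uk}) and
using Eq.~(\ref{surv}), we get
\beq
u_k\lesssim\vartheta\,n_*^{k/2}\,m_k\,(1+|z_{12}|/\ell),\qquad k=2,3,4 .
\label{two}
\eeq
A close triple is suppressed by a second factor $\vartheta$. To see this, consider
three atoms on the line and put $U=\mu(H_3+\mu)^{-1}1$. Then $0\leq U\leq1$,
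$H_3U\leq\mu$ and $e^{-H_3/\mu}1\lesssim U$. Axially, $U$ depends only on the
projection $\bm\xi$ of $(z_1,z_2,z_3)$ on the plane orthogonal to $(1,1,1)$.

Let $\xi=|\bm\xi|$ and $R\geq C_1\ell$, with $C_1$ a large constant. Put
$D=\max\{\xi,R\}$ and $\phi=D^{-5/2}\|U\|_\perp$. Let ${\cal Q}$ be the quadratic
form of $H_3$, without the axial center of mass, evaluated on $D^{-5/2}U$. Testing
$H_3U\leq\mu$ with $D^{-5}U$ gives
\beq
{\cal Q}\leq\frac{25}{8}\int_{\xi>R}\frac{\phi^2}{\xi^2}\,d^2\xi
+\mu\int D^{-5/2}\phi\,d^2\xi .
\eeq

For a lower bound we have ${\cal Q}\geq\frac12\int|\nabla\phi|^2$. By
Eq.~(\ref{dyson}), ${\cal Q}$ also exceeds $c\alpha$ times the integral of $\phi^2$
along the six rays $z_{ij}=0$. We combine these bounds with weights $9/10$ and
$1/10$. The rays cut each circle into arcs of angle $\pi/3$, whose lowest Dirichlet
eigenvalue is $9/\xi^2$. The corresponding Robin eigenvalue exceeds $8/\xi^2$ when
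$\alpha\xi\geq C_1$. Thus
\beq
{\cal Q}\geq\frac{9}{20}\int|\partial_\xi\phi|^2d^2\xi
+\frac{18}{5}\int_{\xi>R}\frac{\phi^2}{\xi^2}\,d^2\xi .
\eeq
We have $18/5>25/8$, and the radial Poincar\'e inequality controls the disc
$\xi<R$. It follows that $\int\phi^2D^{-2}\lesssim\mu\int D^{-5/2}\phi$. By the
Schwarz inequality,
\beq
\int\|U\|_\perp^2D^{-7}d^2\xi\lesssim\mu^2\int D^{-3}d^2\xi\lesssim\mu^2/R .
\eeq
Next we use $U\leq e^{-sH_3}U+\mu s$ with $s=R^2$, at a point with $\xi\leq R$. The
planar heat kernel is $O(R^5D^{-7})$, so Eq.~(\ref{mehler}) gives
$U\lesssim\mu R^2m_3$. Choosing $R=\max\{\xi,C_1\ell\}$, we obtain from
Eq.~(\ref{uk})
\beq
u_k\lesssim n_*^{k/2}\,m_k\,\mu(\ell+\xi)^2,\qquad k=3,4 .
\label{three}
\eeq

We need a version that is only linear in $Y=z_2-(z_1+z_3)/2$, namely
\beq
u_k\lesssim\vartheta^2n_*^{k/2}\,m_k\,(1+|Y|/\ell)\,(1+|z_{13}|)^2,\qquad k=3,4 .
\label{three2}
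\eeq
For $\ell\sqrt\mu\geq1$ this follows from Eq.~(\ref{uk}). Otherwise put
$R=\ell+|z_{13}|+|Y|$. It suffices to show that
$u_k\lesssim n_*^{k/2}m_k\,\mu R(\ell+|z_{13}|)$. If $\mu R^2\geq1$, this follows
from Eq.~(\ref{two}) for the pair $(1,3)$. If $\mu R^2\leq1$, we insert
Eq.~(\ref{three}) in Eq.~(\ref{sub}) with $s=R^2$ and keep only
$V(\br_1-\br_3)$. Under the semigroup we bound $(\ell+\xi)^2$ by
$Cs(1+z_{13}^2/s)(1+Y^2/s)$. The coordinate $Y$ moves freely and independently of
$\br_1-\br_3$, so Eq.~(\ref{surv}) gives the claim.

By one more application of Eq.~(\ref{sub}) with $s=1$, and by Eq.~(\ref{q}), the
last factor in Eq.~(\ref{three2}) can be replaced by $q(\br_1-\br_3)$. For a pair
with coordinates $(\br,\bR)$ we now define
\beq
{\cal V}(\br_3)=V_L(\br_1-\br_3)+V_L(\br_2-\br_3),\qquad
\omega(\br_3)=u_3+n_*^{-1/2}\sup_{\br_4}\frac{u_4}{m_1(\br_4)} .
\eeq
We use the bound with $q$ for the part $tv$ of the potential, and
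Eq.~(\ref{three2}) for the part $\beta_tw$. Since $m_1^2e^{-|x|^2}$ is bounded and
integrable, Eq.~(\ref{qint}) gives
\beq
\int{\cal V}\,\omega\,m_1\,d\nu_1(\br_3)
\lesssim\alpha\vartheta^2n_*^{3/2}\,G(\br)m_c(\bR)
\asymp\ell\mu^2n_*^{-1/2}\,G(\br)m_c(\bR).
\label{flux}
\eeq

\section{Dimensional reduction of the many-body problem}

We regard $\Phi(\br)=\Phi_2(\br,\cdot)$ as a square-integrable function of $\bR$
with values in Fock space. The measure of $\bR$ is normalized to one, with the axial
center of mass on the ring and the relative coordinate $z$ on the line. The pair
density matrix
\beq
\Gamma(\br,\br')=(\Phi(\br),\Phi(\br'))
\eeq
is symmetric, and even in each argument. By Eq.~(\ref{two}),
$\|\Phi(\br)\|\lesssim\ell\mu\,G(\br)$. We set
\beq
A=h_c+K\geq0,\qquad S=W_2\Phi,\qquad\Delta=\ell^2\mu^3 .
\eeq
The integral form of Eq.~(\ref{pull}) is
\beq
\Phi=e^{2\mu s}e^{-sh_L}e^{-sA}\Phi-{\cal R}_s,\qquad
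{\cal R}_s=\int_0^se^{2\mu\tau}e^{-\tau h_L}e^{-\tau A}S\,d\tau .
\label{duh}
\eeq
The functions $\Phi$, $S$ and ${\cal R}_s$ are pointwise nonnegative.

\subsection{Action of the gas on a pair}

We first prove that
\begin{align}
(S(\br),e^{-\tau A}\Phi(\br'))&\lesssim\Delta\,G(\br)G(\br'),
&&0\leq\tau\leq2/\mu,\label{S1}\\
(S(\br),e^{-\tau A}S(\br'))&\lesssim\Delta\sqrt{\mu/\tau}\;G(\br)G(\br'),
&&2\leq\tau\leq2/\mu.\label{S2}
\end{align}
Since $e^{-\tau h_c}$ is a positive contraction and $m_c$ is square integrable, it
suffices to prove these bounds at fixed $\bR,\bR'$, with $K$ in place of $A$ and an
extra factor $m_c(\bR)m_c(\bR')$. A prime on a function refers to the second pair,
and we display only the positions of further atoms. Integrals are taken with
$\nu_1$.

Let $k_\tau$ be the kernel of $e^{-\tau h_1}$ on the ring. For a nonnegative Fock
vector $\Xi$, dropping the interactions of one atom gives
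\beq
\hat\psi(\bu)e^{-\tau K}\Xi\leq e^{\mu\tau}\int k_\tau(\bu,\bu')\,
e^{-\tau K}\hat\psi(\bu')\Xi\,d\nu_1(\bu') .
\label{thru}
\eeq
Since $W_2=\int{\cal V}\,\hat\psi^+\hat\psi$, we get
\beq
(S,e^{-\tau K}\Phi_2')\lesssim\int{\cal V}(\bu)u_3(\bu)\,k_\tau(\bu,\bu')\,u_3'(\bu').
\eeq
By Eqs.~(\ref{two}) and (\ref{mehler}), the integral over $\bu'$ is at most
$C\ell\mu n_*^{1/2}G(\br')m_c(\bR')m_1(\bu)$. Equation (\ref{flux}) then proves
Eq.~(\ref{S1}).

For Eq.~(\ref{S2}) we use Eq.~(\ref{thru}) and the identity
$\hat\psi(\bu')S'=[{\cal V}'(\bu')+W_2']\Phi_3'(\bu')$. In the term with $W_2'$ we
use Eq.~(\ref{thru}) again, now on $\Phi_3(\bu)$. The result is
\begin{align}
(S,e^{-\tau K}S')\lesssim{}&\int{\cal V}(\bu)u_3(\bu)\,k_\tau(\bu,\bu')\,
{\cal V}'(\bu')u_3'(\bu')\nonumber\\
&+\int{\cal V}(\bu)u_4(\bu,\bw)\,k_\tau(\bu,\bu')k_\tau(\bw,\bw')\,
{\cal V}'(\bw')u_4'(\bw',\bu') .
\end{align}
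In the first line we use $k_\tau(\bu,\bu')\lesssim\tau^{-1/2}m_1(\bu)m_1(\bu')$. In
the second we use $u_4(\bu,\bw)\leq n_*^{1/2}\omega(\bu)m_1(\bw)$, its primed
analog, and $e^{-\tau h_1}m_1\lesssim m_1$. Each line then contains two copies of
Eq.~(\ref{flux}). The total coefficient is $\ell^2\mu^4[(n_*\sqrt\tau)^{-1}+1]$.
This proves Eq.~(\ref{S2}), because $n_*\geq\sqrt\mu$ and $\mu\tau\leq2$.

Put $\tilde\Phi=e^{2\mu}e^{-h_L}e^{-A}\Phi$. By Eq.~(\ref{duh}),
$0\leq{\cal R}_1\leq\tilde\Phi$. Equations (\ref{S1}), (\ref{surv}) and (\ref{q})
therefore give, at every $\br$,
\beq
\|{\cal R}_1\|^2\leq({\cal R}_1,\tilde\Phi)\lesssim
\Delta\,(e^{-h}G)\int_0^1e^{-\tau h}G\,d\tau\lesssim\Delta\min\{G,q\}^2 .
\label{R1}
\eeq
Applying Eq.~(\ref{S2}) to the double time integral $\|{\cal R}_s-{\cal R}_1\|^2$,
we obtain
\beq
\|{\cal R}_s\|^2\lesssim\Delta\,(1+\mu^{1/2}s^{3/2})\,G^2,\qquad1\leq s\leq1/\mu .
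\label{Rs}
\eeq

\subsection{Factorization of the pair density}

Let $\Pi_E$ be the spectral projection on $A>E$, and let
$\Sigma(E)=\sup_\br\|\Pi_E\Phi(\br)\|/G(\br)$. For all $E$ we have
$\Sigma(E)\lesssim\ell\mu$. We apply $\Pi_E$ to Eq.~(\ref{duh}) with $s=C_2/E$. By
Eq.~(\ref{surv}), the first term on the right has norm at most
$Ce^{-C_2}\Sigma(E)G$, which can be absorbed if $C_2$ is a large constant. Equation
(\ref{Rs}) then gives
\beq
\Sigma(E)^2\lesssim\Delta\,(1+\mu^{1/2}E^{-3/2}),\qquad C_2\mu\leq E\leq1 .
\eeq
Hence $(\Phi,\min\{A,1\}\Phi)\leq G^2\int_0^1\Sigma(E)^2dE\lesssim\Delta G^2$. In
words, removing a pair leaves the gas with a truncated mean excitation energy of
order $\mu$. By the Schwarz inequality,
\beq
|(\Phi(\br),e^{-\tau A}\Phi(\br'))-\Gamma(\br,\br')|\lesssim\Delta\,G(\br)G(\br'),
\qquad0\leq\tau\leq2 .
\label{slow}
\eeq

We now take the scalar product of Eq.~(\ref{duh}) with $\Phi(\br')$, for
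$0\leq s\leq1$. We use Eqs.~(\ref{S1}), (\ref{slow}) and (\ref{images}), together
with $\Gamma\lesssim\ell^2\mu^2G(\br)G(\br')$ and $1/L\leq\mu$. With $h$ acting on
$\br$, this yields
\beq
|\Gamma-e^{-sh}\Gamma|\lesssim\Delta\,M(\br)M(\br').
\eeq
By Eq.~(\ref{liou}), $\Gamma(\br,\br')=f(\br)\Gamma_1(\br')+O(\Delta M(\br)M(\br'))$,
where $\Gamma_1(\br')=\Lambda\Gamma(\cdot,\br')$. We apply $\Lambda$ in the variable
$\br'$ and use the symmetry of $\Gamma$. This gives
$\Gamma_1={\cal C}f+O(\Delta M)$ with ${\cal C}=\Lambda\Gamma_1=O(\ell^2\mu^2)$.
Thus
\beq
|\Gamma(\br,\br')-{\cal C}f(\br)f(\br')|\lesssim\Delta\,M(\br)M(\br').
\label{fact}
\eeq

It remains to replace $M$ by $q$ on the diagonal. By Eq.~(\ref{R1}),
$0\leq\|\tilde\Phi\|^2-\|\Phi\|^2\leq2({\cal R}_1,\tilde\Phi)\lesssim\Delta q^2$. By
Eqs.~(\ref{slow}), (\ref{fact}) and (\ref{q}),
$\|\tilde\Phi\|^2=e^{4\mu}{\cal C}(e^{-h_L}f)^2+O(\Delta q^2)$. Finally,
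$e^{-h_L}f=f+O(q/L)$ by Eq.~(\ref{images}), and $f\lesssim q$. We arrive at
\beq
|\Gamma(\br,\br)-{\cal C}f(\br)^2|\lesssim\ell^2\mu^3\,q(\br)^2 .
\label{contact}
\eeq
This estimate takes the place of the Gaussian ansatz. The transverse and axial
structure of a close pair is that of the confined two-body problem, and the rest of
the gas enters only through the number ${\cal C}$.

\subsection{Reduction of the pressure}

Along the path $V_t$, the pressure is the maximum of finitely many continuously
differentiable functions of $t$. It is therefore Lipschitz, and for almost every
$t$ the Hellmann-Feynman theorem gives
\beq
\frac{dp_L}{dt}=-\frac12\int\dot V_t\,\Gamma(\br,\br)\,d\nu
=-\frac12\int\dot V_t\,\big[\Gamma(\br,\br)-{\cal C}f^2\big]d\nu .
\eeq
The second equality is Eq.~(\ref{path}), so the value of ${\cal C}$ is never needed.
From Eqs.~(\ref{contact}), (\ref{qint}) and (\ref{path}),
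\beq
\big|p_L[v]-p_L[\beta_0w]\big|\lesssim\ell^2\mu^3
\int_0^1dt\int\big(vq_t^2+|\dot\beta_t|\,wM^2\big)d\nu
\lesssim\ell^2\mu^3\alpha=\ell\mu^3 ,
\label{ref}
\eeq
where the brackets indicate the pair potential.

For unbounded $v$ we apply Eq.~(\ref{ref}) to $\min\{v,n\}$ and let $n\to\infty$. By
monotone convergence of forms, $\alpha$ and each $E(N,L)$ converge. The value
$\beta_0$ depends continuously on $\alpha$, and by Sec.~III\,A the relevant $N$ stay
bounded. Hence Eq.~(\ref{ref}) holds for every admissible $v$, in particular for
hard rods of length $0<a\leq b$ in $d=0$.

It holds in the same way for $g\delta(z)$, which is the form limit of narrow square
barriers, and then for $g\to\infty$, which is the case $a=0$. The reference pressure
$p_L[\beta_0w]$ is the same for $d=2$ and $d=0$ and is determined by $a$. Using
Eq.~(\ref{ref}) once for $v$ and once for the solvable model proves
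Eq.~(\ref{main}). \hfill$\square$

\section{Equation of state}

\subsection{Energy at fixed density}

Let $p$ and $p^a$ be the pressures in the thermodynamic limit. By the standard
equivalence of ensembles \cite{ruelle}, the energy per unit length is
$e(\rho)=\sup_{\mu\geq0}[\mu\rho-p(\mu)]$. For the solvable models
\cite{LL,girardeau},
\beq
e^a(\rho)=\frac{\rho^3}{2}f_{\rm LL}\Big(\frac{2}{\rho|a|}\Big)\quad(a<0),\qquad
e^a(\rho)=\frac{\pi^2\rho^3}{6(1-\rho a)^2}\quad(a\geq0).
\eeq
Put $\mu_\rho=\rho^2/(1+\ell\rho)$. When $\mu_\rho$ is small we have
$e^a(\rho)\lesssim\rho\mu_\rho$, because
$f_{\rm LL}(\gamma)\leq\min\{\gamma,\pi^2/3\}$. The trial density $cn_*$ then gives
$p^a(\mu)\gtrsim\mu n_*$. By Eq.~(\ref{main}) the same holds for $p$ at small $\mu$.

The concave functions $\mu\rho-p(\mu)$ and $\mu\rho-p^a(\mu)$ vanish at $\mu=0$. By
the last bound they are negative at $\mu=C\mu_\rho$ if $C$ is large. Both maxima
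therefore lie in $[0,C\mu_\rho]$, and Eq.~(\ref{main}) gives
\beq
|e(\rho)-e^a(\rho)|\leq C\,\frac{\ell\rho^6}{(1+\ell\rho)^3}
\qquad\mbox{whenever}\quad\frac{\rho^2}{1+\ell\rho}\leq c,
\qquad\ell\asymp1+|a| .
\label{eos}
\eeq
The condition says only that the energy per particle is small compared with the
transverse gap. The scattering length $a_s$ need not be small.

For $\ell\rho\ll1$, the strong-coupling expansion of $f_{\rm LL}$ gives
\beq
e(\rho)=\frac{\pi^2}{6}\rho^3\Big[1+2\rho a+3(\rho a)^2+O\big((\ell\rho)^3\big)\Big]
\label{second}
\eeq
for either sign of $a$. For $d=0$ this is the second-order term asked for in
Ref.~\cite{ARS}. For $d=2$ it shows that the same expansion holds in the waveguide.

\subsection{Comparison with the generalized Lieb-Liniger theory}

Let $d=2$, and let $v$ have range $b_0\leq1$. We recover Olshanii's two-body formula
\cite{olshanii} with an error term. By monotone approximation we may take $v$
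bounded. We return to Lebesgue measure and put
$\chi_0=(2\pi)^{-1/2}e^{-|x|^2/4}$. The heat kernel of $-\nabla^2+|x|^2/4-1$ is
\beq
{\cal K}_s=\frac{e^s}{4\pi\sinh s}\,\frac{1}{\sqrt{4\pi s}}
\exp\Big[-\frac{(|x|^2+|x'|^2)\cosh s-2x\cdot x'}{4\sinh s}-\frac{(z-z')^2}{4s}\Big].
\eeq
The zero-energy Green function
${\cal G}=\int_0^\infty[{\cal K}_s-\chi_0(x)\chi_0(x')(4\pi s)^{-1/2}]ds$ approaches
$-\frac12\chi_0(x)\chi_0(x')|z-z'|$ at large axial distance. For
$|\br|,|\br'|\leq b_0$ we subtract the free 3D heat kernel under the integral.
Setting $\br=\br'=0$ then changes the integrand by
$O(s^{-1/2}\min\{1,b_0^2/s\})$. Hence
\beq
{\cal G}-\frac{1}{4\pi|\br-\br'|}
=\frac{1}{2\pi}\int_0^\infty\Big[\frac{1}{e^{2s}-1}-\frac{1}{2s}\Big]
\frac{ds}{\sqrt{4\pi s}}+O(b_0)=-\frac{C_0}{4\pi}+O(b_0),
\eeq
where $C_0=|\zeta(1/2)|/\sqrt2\simeq1.0326$.

The function $\psi=\ell\chi_0f\geq0$ behaves as $\chi_0(|z|-a)$ at infinity. It
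therefore satisfies $\psi=-a\chi_0-{\cal G}v\psi$ and $\int\chi_0v\psi=2$. The free
3D scattering solution $f_s\geq0$ obeys $f_s=1-(-\nabla^2)^{-1}vf_s$ and
$\int vf_s=4\pi a_s$. We multiply the equation for $\psi$ by $vf_s$ and integrate:
\beq
\int v\psi=4\pi a_s\Big\{-a\chi_0(0)\,[1+O(b_0^2)]
+\Big[\frac{C_0}{4\pi}+O(b_0)\Big]\int v\psi\Big\}.
\eeq
Since $\chi_0(0)\int v\psi=2+O(b_0^2)$ and $a_s\leq b_0$, it follows that
\beq
a=-\frac{1}{a_s}+C_0+O(b_0^2/a_s).
\label{olsh}
\eeq

Now let $a_s\to0$ with $b_0/a_s$ bounded, as for hard spheres, and with
$\gamma=2a_s/\rho$ fixed. Equations (\ref{eos}) and (\ref{olsh}) give
\beq
e(\rho)=\frac{\rho^3}{2}\Big[f_{\rm LL}(\gamma)
+C_0\,a_s\,\gamma f_{\rm LL}'(\gamma)+O(a_s^2)\Big].
\label{shift}
\eeq
The first term is the result of Ref.~\cite{LSY}. The second is the exact leading
effect of the finite width, and it is positive. The choice $\sigma=1$ in
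Eq.~(\ref{gll}) shows instead that $e_{\rm G}\leq\frac12\rho^3f_{\rm LL}(\gamma)$. In
this regime the Gaussian ansatz thus moves the energy in the wrong direction. Its
relative error is at least of order $a_s$, while that of $e^a$ is $O(a_s^2)$.

\subsection{Optimality of the error}

At weak coupling the Gaussian trial state shows that Eq.~(\ref{main}) cannot be
improved. Let $d=2$, and let $v$ equal $\epsilon$ on the unit ball and zero outside.
The product state that is uniform in $z$ and has transverse width $\sigma$ gives
\beq
p(\mu)\geq\mu\rho-\frac{\rho}{2}\Big(\frac1{\sigma^2}+\sigma^2-2\Big)
-\frac{g_\sigma\rho^2}{2},\qquad
g_\sigma=\int\frac{v(\br)\,e^{-|x|^2/2\sigma^2}}{2\pi\sigma^2}\,d^3\br .
\eeq
At $\sigma=1$ one has $\partial_\sigma g_\sigma\leq-g_1$. We choose $\rho=\mu/g_1$ and
$\sigma=1+\mu/8$. This gives $g_1p\geq\mu^2/2+\mu^3/32-O(\mu^4)$, uniformly in
$\epsilon$.

As $\epsilon\to0$ at fixed $\mu$, Eq.~(\ref{alpha}) gives $|a|g_1\to2$, and
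$f_{\rm LL}(\gamma)\sim\gamma$ gives $g_1p^a\to\mu^2/2$. Therefore
\beq
\liminf_{\epsilon\to0}\frac{p(\mu)-p^a(\mu)}{1+|a|}\geq\frac{\mu^3}{64}-O(\mu^4).
\eeq
In a bound uniform in $v$, the factor $\mu^3$ in Eq.~(\ref{main}) cannot be replaced
by $o(\mu^3)$.

\section{Conclusions}

We have proved that a repulsive Bose gas in a harmonic waveguide has the pressure of
the Lieb-Liniger or hard-rod gas with the same 1D scattering length, up to an error
$C(1+|a|)\mu^3$ of optimal order. The proof replaces the Gaussian ansatz for the
field operator by the estimate (\ref{contact}) on the exact pair density. It yields
the leading confinement correction (\ref{shift}) to the many-body energy and the
universal second-order term (\ref{second}) of the dilute gas, both in the waveguide
and in one dimension.

We have not determined the coefficient of the remainder. In the mean-field regime
the remainder has the order of the width correction in Eq.~(\ref{gll}) and of the
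three-body term of Refs.~\cite{muryshev,mazets}. The proof uses $v\geq0$, zero
temperature and axial translation invariance. It therefore does not cover the
attractive solitons and the optical lattices that are also discussed in
Ref.~\cite{sala}.

\begin{thebibliography}{99}

\bibitem{ARS} Agerskov, J., Reuvers, R., Solovej, J.P.:
Ground state energy of dilute Bose gases in 1D. arXiv:2203.17183

\bibitem{ABGG} Astrakharchik, G.E., Blume, D., Giorgini, S., Granger, B.E.:
Quasi-one-dimensional Bose gases with a large scattering length.
Phys. Rev. Lett. {\bf 92}, 030402 (2004)

\bibitem{ABKLM} Astrakharchik, G.E., Boronat, J., Kurbakov, I.L., Lozovik, Yu.E.,
Mazzanti, F.: Low-dimensional weakly interacting Bose gases: nonuniversal
equations of state. Phys. Rev. A {\bf 81}, 013612 (2010)

\bibitem{dyson} Dyson, F.J.: Ground-state energy of a hard-sphere gas.
Phys. Rev. {\bf 106}, 20 (1957)

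\bibitem{girardeau} Girardeau, M.: Relationship between systems of impenetrable
bosons and fermions in one dimension. J. Math. Phys. {\bf 1}, 516 (1960)

\bibitem{HO} Hoffmann-Ostenhof, M., Hoffmann-Ostenhof, T.:
``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of
atoms and molecules. Phys. Rev. A {\bf 16}, 1782 (1977)

\bibitem{ilg} Ilg, T., Kumlin, J., Santos, L., Petrov, D.S., B\"uchler, H.P.:
Dimensional crossover for the beyond-mean-field correction in Bose gases.
arXiv:1806.01784

\bibitem{LL} Lieb, E.H., Liniger, W.: Exact analysis of an interacting Bose gas. I.
Phys. Rev. {\bf 130}, 1605 (1963)

\bibitem{LS} Lieb, E.H., Seiringer, R.: Derivation of the Gross-Pitaevskii equation
for rotating Bose gases. Commun. Math. Phys. {\bf 264}, 505 (2006)

\bibitem{LSY} Lieb, E.H., Seiringer, R., Yngvason, J.: One-dimensional behavior of
dilute, trapped Bose gases. Commun. Math. Phys. {\bf 244}, 347 (2004)

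\bibitem{mazets} Mazets, I.E., Schumm, T., Schmiedmayer, J.: Breakdown of
integrability in a quasi-1D ultracold bosonic gas.
Phys. Rev. Lett. {\bf 100}, 210403 (2008)

\bibitem{muryshev} Muryshev, A., Shlyapnikov, G.V., Ertmer, W., Sengstock, K.,
Lewenstein, M.: Dynamics of dark solitons in elongated Bose-Einstein condensates.
Phys. Rev. Lett. {\bf 89}, 110401 (2002)

\bibitem{olshanii} Olshanii, M.: Atomic scattering in the presence of an external
confinement and a gas of impenetrable bosons. Phys. Rev. Lett. {\bf 81}, 938 (1998)

\bibitem{OD} Olshanii, M., Dunjko, V.: Short-distance correlation properties of the
Lieb-Liniger system and momentum distributions of trapped one-dimensional atomic
gases. Phys. Rev. Lett. {\bf 91}, 090401 (2003)

\bibitem{pickl} Pickl, P.: Derivation of the time dependent Gross-Pitaevskii
equation with external fields. Rev. Math. Phys. {\bf 27}, 1550003 (2015)

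\bibitem{ruelle} Ruelle, D.: Statistical Mechanics: Rigorous Results.
Benjamin, New York (1969)

\bibitem{sala} Salasnich, L.: Discrete bright solitons in Bose-Einstein condensates
and dimensional reduction in quantum field theory. arXiv:1411.0160

\bibitem{SPR} Salasnich, L., Parola, A., Reatto, L.: Transition from 3D to 1D in
Bose gases at zero temperature. Phys. Rev. A {\bf 70}, 013606 (2004)

\bibitem{SY} Seiringer, R., Yin, J.: The Lieb-Liniger model as a limit of dilute
bosons in three dimensions. Commun. Math. Phys. {\bf 284}, 459 (2008)

\bibitem{tan} Tan, S.: Large momentum part of a strongly correlated Fermi gas.
Ann. Phys. {\bf 323}, 2971 (2008)

\end{thebibliography}

\end{document}
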